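\documentclass[12pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{defin}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{observation}{Observation}
\newtheorem{condition}{Condition}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}

\title{The chromatic number of three-dimensional space is at least 10}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The chromatic number of three-dimensional Euclidean space is known to lie between 7 and 15. We raise the lower bound to 10. A recent theorem of Koshelev, Kupavskii and Voronov allows the color classes to be taken measurable. We turn a measurable coloring into a map, and show that no map of space has 9 colors. The map need not be locally finite, its boundaries may contain pieces of unit spheres, and any number of regions may meet at a vertex. Along the way we prove that a measurable coloring of the sphere of radius 1 needs 6 colors.
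\end{abstract}

\section{Introduction}

The chromatic number $\chi(\R^d)$ is the least number of colors in a coloring of $\R^d$ with no monochromatic pair at distance 1. Finding $\chi(\R^2)$ is the Hadwiger--Nelson problem, and this paper concerns the next dimension. Raiskii \cite{Raiskii} proved that $\chi(\R^3)\ge5$, and Nechushtan \cite{Nechushtan} improved this to 6. Colorings with 15 colors were found by Coulson \cite{Coulson} and by Radoi\v{c}i\'c and T\'oth \cite{RT}.

For measurable color classes, de Oliveira Filho and Vallentin \cite{OV} obtained $\chi_{mes}(\R^3)\ge7$. In 2026, OpenAI \cite{OpenAI} showed that $\chi(\R^2)\ge6$ by reducing arbitrary colorings of the plane to measurable ones. Such a reduction was then proved for $d=3$ by Koshelev, Kupavskii and Voronov \cite{KKV}, and for $d\ge4$ by Davies \cite{Davies}. The resulting bounds are
\[
7\le\chi(\R^3)=\chi_{mes}(\R^3)\le15 .
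\]

A parallel line of work deals with colorings of maps. A locally finite map in the plane needs 6 colors \cite{Woodall,Townsend}. Voronov \cite{Voronov} proved that 7 colors are needed when an interval of distances is forbidden. Sokolov and Voronov \cite{SV} obtained the same bound for locally finite maps that have no unit arcs in their boundaries and no trichromatic vertices of degree above 3. They asked whether the last two restrictions can be dropped. In dimension three, Cherkashin, Kanel-Belov, Strukov and Voronov \cite{slices} used multichromatic points to show that
\[
\chi(\R^3\times[0,\varepsilon]^6)\ge10\qquad(\varepsilon>0).
\]

We prove that no thickening and no assumptions on the color classes are needed for this bound:
\[
\chi(\R^3)\ge10 .
\]
The number 10 has a simple origin. In a map in general position, four colors meet at a point $u$ and are absent from the unit sphere around $u$. Three more colors meet at a point $v$ of this sphere. The circle of points at distance 1 from both $u$ and $v$ needs another three. This count fails in the situations excluded in \cite{SV}. If many regions meet at $u$, then two of their colors may reappear on the two sides of a piece of the sphere. Also, a measurable coloring need not have regions or vertices at all. Most of the paper deals with these two difficulties. We do not settle the planar question of \cite{SV}.

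The exclusion of colors by a connected boundary comes from \cite[Propositions 1 and 2]{SV}. Section \ref{sec_five} follows the outline of the planar argument in \cite{OpenAI}: one attaches a graph of colors to each point, shows that the points with a cycle are isolated, and finds continua through such a point. Our proofs of these steps, and the final contradiction, are different. The use of density points and of an irrational rotation goes back to Falconer \cite{Falconer}.

\section{Preliminaries}

Throughout, $M$ is either $\R^3$ or a sphere $\Sp\subset\R^3$ of radius 1, and $n=\dim M$. All distances are Euclidean. We write $S(x)$ for the unit sphere centered at $x$, and $\omega(x)=S(x)\cap M$. A set \emph{straddles} $S(x)$ if it has a point strictly inside $S(x)$ and a point strictly outside. A \emph{continuum} is a compact connected set with more than one point.

\begin{condition}[``proper'']
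No two points of the same color are at distance 1.
\end{condition}

\begin{condition}[``map'']\label{cond_map}
A map of $M$ with $k$ colors is a cover of $M$ by closed sets $F_1,\dots,F_k$ such that, for every color $a$ and every $x\in F_a$, no connected subset of $F_a$ straddles $S(x)$.
\end{condition}

For a set of colors $\sigma$ put $F_\sigma=\bigcap_{a\in\sigma}F_a$. A continuum in $F_\sigma$ is called a \emph{$\sigma$-continuum}. When some of the sets $F_\sigma$ are used to cover a circle or a sphere, we call them \emph{labels}.

\begin{defin}
The multicolor of a point $x$ is $\mu(x)=\{a: x\in F_a\}$. The graph $E(x)$ has vertex set $\mu(x)$, and $ab$ is an edge if every neighborhood of $x$ contains an $\{a,b\}$-continuum.
\end{defin}

For $y$ close to $x$ we have $\mu(y)\subset\mu(x)$ and $E(y)\subset E(x)$.

\begin{defin}
The zone of a continuum $K$ is the open set
\[
Z(K)=\{z\in M: K\text{ straddles }S(z)\}.
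\]
\end{defin}

\begin{observation}\label{obs}
\begin{enumerate}
\item[(a)] The zone of a $\sigma$-continuum misses $F_a$ for all $a\in\sigma$.
\item[(b)] A connected subset of $F_a$ has diameter at most 1. No point of $F_a$ is at distance 1 from an interior point of $F_a$.
\item[(c)] If an open set $U$ has no pair at distance 1, then $\overline U$ satisfies the requirement on $F_a$ in Condition \ref{cond_map}.
\end{enumerate}
\end{observation}

Only (c) needs a comment. A connected subset of $\overline U$ straddling $S(x)$, with $x\in\overline U$, meets $S(x')$ for some $x'\in U$. The set of points at distance 1 from a point of $U$ is open, so it would then meet $U$.

We use the following standard facts \cite{HW,Nadler}.
\begin{itemize}
\item Every neighborhood of a point of a continuum contains a subcontinuum. Consequently, a finite union of closed sets containing no continua contains no continuum.
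\item If no component of a compact set meets both of two given closed subsets, then the set splits into two disjoint closed parts, one containing each subset.
\item A connected surface is not disconnected by a relatively closed subset containing no continuum.
\end{itemize}

We also need two elementary pieces of geometry.
\begin{itemize}
\item If $\|x-y\|=1$, then a unit chord of the circle $S(x)\cap S(y)$ subtends the angle $\alpha=\arccos\frac13$. The number $\alpha/\pi$ is irrational, and $5\alpha<2\pi$.
\item A \emph{square} on a unit sphere is the set of directions $(x_1,x_2,1)$ with $|x_1|,|x_2|\le\frac34$, in some orthonormal frame. Its opposite sides are at distance at least $6/\sqrt{34}>1$. It lies in a cap of angular radius $\arccos(4/\sqrt{34})<47^\circ$, which occupies less than $1/6$ of the sphere. Hence any six points of the sphere are avoided by some square.
\end{itemize}

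\section{Main result}

\begin{theorem}\label{t_main}
Every proper coloring of $\R^3$ uses at least 10 colors. Thus
\[
10\le\chi(\R^3)\le15 .
\]
\end{theorem}

\begin{theorem}\label{t_sphere}
Every proper measurable coloring of the sphere of radius 1 uses at least 6 colors.
\end{theorem}

For nonmeasurable colorings we rely on \cite[Theorem 1.1]{KKV}: \emph{if $\R^3$ has a proper $k$-coloring, then it has a proper Lebesgue measurable $k$-coloring}. That preprint in turn rests on the rigidity theorem of \cite{OpenAI}. Our proofs of $\chi_{mes}(\R^3)\ge10$ and of Theorem \ref{t_sphere} use neither of these results.

The passage from measurable colorings to maps is proved in the Appendix.

\begin{proposition}\label{p_map}
If $M$ has a proper measurable $k$-coloring, then it has a map with $k$ colors in which every $F_a$ is the closure of an open set.
\end{proposition}

\section{Simple properties of maps}

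\begin{proposition}\label{p_zone}
\begin{enumerate}
\item[(a)] Let $K$ be a continuum, $x\in K$ and $y\in\omega(x)$. If $K$ has a point strictly inside $S(y)$, then $Z(K)$ contains all points near $y$ that are strictly outside $S(x)$. The same holds with ``inside'' and ``outside'' interchanged. In particular, $\omega(x)\subset\overline{Z(K)}$.
\item[(b)] If $y\in\omega(x)$, then $\mu(y)$ is neither a single vertex nor an edge of $E(x)$.
\item[(c)] In $\R^3$, the zone $Z(K)$ contains a round sphere with at most two points removed. This sphere tends to $S(u)$ as $K$ shrinks to a point $u$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The first two assertions follow from the definition. For the third, fix $p\in K\setminus\{x\}$. The points $y$ with $\|p-y\|\ne1$ are dense in $\omega(x)$.

(b) A single vertex is excluded by Observation \ref{obs}(b). If $ab$ is an edge, apply (a) to $\{a,b\}$-continua approaching $x$. This shows that $y$ is a limit of points having other colors, so $y$ has another color too.

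(c) Take distinct $p_1,p_2,p_3\in K$ and the sphere $\sum_i\|z-p_i\|^2=3$. A point of this sphere lies in $Z(K)$ unless all three distances equal 1. There are at most two such points.
\end{proof}

\begin{proposition}\label{p_circle}
Let $\Gamma\subset M$ be a circle of radius greater than $1/2$, and let $R$ be its rotation by the angle $\beta$ subtended by a unit chord. Suppose that $\Gamma$ is covered by two classes of labels, and that any two labels in one class have a common color. Then one of the classes covers a closed set $X$ with $\emptyset\ne X\subsetneq\Gamma$ and $R^2X\subset X$. In particular, $\beta\ne\alpha$.
\end{proposition}

\begin{proof}
Let $O_i$ be the union of the interiors, relative to $\Gamma$, of the labels in class $i$. Put $X_i=\overline{O_i}$, so that $X_1\cup X_2=\Gamma$. If $y\in O_i$, then a short arc around $y$ straddles $S(Ry)$, so $Ry$ lies in no label of class $i$. Thus $RO_i\cap X_i=\emptyset$. This gives $RX_i\subset X_{3-i}$ and $X_i\ne\Gamma$, and we take a nonempty $X_i$. For $\beta=\alpha$ every forward orbit of $R^2$ is dense, so no such set exists.
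\end{proof}

\section{Nodes}\label{sec_nodes}

We need a substitute for the vertices of a locally finite map. Let $W$ be the set of points with at least $n+1$ colors. In this section we assume that $W$ contains no continuum. A \emph{piece} is a compact, relatively open subset of $W$. There are countably many pieces, and they form a base of $W$.

All chains have coefficients modulo 2. An \emph{$(n-1)$-cycle} of colors is a family of $n$-element sets of colors in which every $(n-1)$-element set is contained an even number of times. An example is the family $\partial\rho$ of all $n$-element subsets of an $(n+1)$-element set $\rho$.

Fix triangulations $\mathcal T_j$ of $M$ with mesh tending to zero, and assign to each vertex one of its colors. A simplex has \emph{type} $\sigma$ if its vertices receive distinct colors, forming the set $\sigma$. For $|t|=n$, the $(n-1)$-simplices of type $t$ form disjoint paths and cycles in the dual graph. We call these \emph{$t$-paths}. Their ends are exactly the $n$-simplices that have a type containing $t$. As $j\to\infty$, the $t$-paths accumulate only on $F_t$, and their ends only on $W$.

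Given a piece $Q$, choose a bounded open set $V\supset Q$ with $\overline V\cap W=Q$. Let $z_j(Q)$ be the sum of $\partial\rho$ over the $n$-simplices in $V$ that have a type $\rho$. For large $j$ this does not depend on $V$. After passing to a subsequence, $z_j(Q)$ is eventually constant for every $Q$. We call its value $z(Q)$ the \emph{charge} of $Q$. The charge is an $(n-1)$-cycle and is additive over disjoint pieces. It contains $t$ exactly when $V$ holds an odd number of ends of $t$-paths for large $j$.

\begin{defin}
A node is a point every neighborhood of which contains a piece of nonzero charge.
\end{defin}

The nodes form a closed subset of $W$. By compactness, a piece without nodes has zero charge. If $x$ is isolated among the nodes, then all small pieces containing $x$ have the same charge $z(x)\ne0$.

\begin{lemma}\label{l_node}
For every node $x$ there is a nonzero $(n-1)$-cycle whose members are cliques of $E(x)$. If $x$ is isolated, then for every $t\in z(x)$ some $t$-continuum passes through $x$.
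\end{lemma}

\begin{proof}
We show that if $t\in z(Q)$, then some $t$-continuum contains a node of $Q$. Both assertions follow by shrinking $Q$ to $x$, since there are only finitely many cycles.

Suppose not. A continuum in $F_t\cup W$ lies in $F_t$, because its part outside $W$ is dense in it. So no node of $Q$ lies on a continuum in $F_t\cup W$. Each of these nodes therefore has arbitrarily small neighborhoods whose boundaries miss $F_t\cup W$. A finite union $V$ of such neighborhoods contains all nodes of $Q$ and satisfies $V\cap W\subset Q$. Then $z(V\cap W)=z(Q)$. For large $j$ no $t$-path crosses $\partial V$, so the number of ends in $V$ is even. This contradicts $t\in z(Q)$.
\end{proof}

A \emph{box} is a subset of $M$ homeomorphically identified with $[-1,1]^n$. The faces $x_n=-1$ and $x_n=1$ are its bottom and top, and the other faces are its sides. The next statement is a variant of Lebesgue's covering theorem. Its proof is in the Appendix.

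\begin{lemma}\label{l_box}
Let $P$ be a box in which no monochromatic continuum joins two opposite sides. Let $D^-,D^+\subset P$ be disjoint closed sets that contain the bottom and the top, respectively, and together contain all nodes in $P$. Then for some $t$ with $|t|=n$ there is a $t$-continuum in $P$ meeting both $D^-$ and $D^+$.
\end{lemma}

In particular, \emph{a box in which no monochromatic continuum joins opposite faces contains a node}. Applying this to a square on $\Sp$ or to a cube of side 2 in $\R^3$, we see that nodes exist.

\section{Five colors on the unit sphere}\label{sec_five}

\begin{lemma}\label{l_five}
There is no map of $\Sp$ with five colors.
\end{lemma}

In this section we assume that such a map is given. If $C$ is a cycle of length at least 4 in $E(x)$, then Proposition \ref{p_zone}(b) shows that $\omega(x)$ is covered by the \emph{labels of $C$}. These are the colors outside $C$ and the diagonals of $C$, that is, its pairs of nonconsecutive colors.

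\begin{proposition}\label{p_cycles}
\begin{enumerate}
\item[(a)] No continuum has three colors, and no graph $E(x)$ contains a triangle.
\item[(b)] If $E(x)$ contains a 4-cycle, then $x$ has only four colors.
\item[(c)] If $C$ is a cycle in $E(x)$, then for each diagonal of $C$ some open arc of $\omega(x)$ meets no other label of $C$.
\end{enumerate}
\end{proposition}

\begin{proof}
In each case, failure leads to a cover of a circle $\omega(x)$ that is forbidden by Proposition \ref{p_circle}.

(a) If $x$ lies on a continuum with three colors, then the other two colors cover $\omega(x)$, by Proposition \ref{p_zone}(a). If $E(x)$ contains a triangle $t$, then $\omega(x)$ is covered by $F_t$ and the other two colors. Since $F_t$ contains no arc, the two colors suffice.

(b) Let the cycle be $abcd$, and suppose that $x$ has the fifth color $e$. By Proposition \ref{p_zone}(b), the circle is covered by the classes $\{ac,ae,ce\}$ and $\{bd,be,de\}$.

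(c) A 4-cycle has three labels, so only two remain when one is omitted. For a 5-cycle, the disjointness graph of any four diagonals is a path, which is bipartite.
\end{proof}

By (a), Section \ref{sec_nodes} applies.

\begin{proposition}\label{p_isol2}
Every node is isolated.
\end{proposition}

\begin{proof}
Let nodes $x_m\ne x$ tend to $x$. Passing to a subsequence, we may assume that the directions from $x$ to $x_m$ tend to a direction $v$, and that one cycle $C$ lies in $E(x)$ and in all $E(x_m)$.

For each diagonal $\ell$ choose a point $y_\ell$ on the arc given by Proposition \ref{p_cycles}(c). The circle $\lambda_\ell=\omega(y_\ell)$ passes through $x$. We make the choices so that the tangents of these circles at $x$ are distinct and not parallel to $v$. Choose also $y_\ell'\in\omega(x_m)$ tending to $y_\ell$, and put $\lambda_\ell'=\omega(y_\ell')$. For large $m$, an arc of $\omega(x_m)$ around $y'_\ell$ misses the other labels, and so lies in $F_\ell$.

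Fix a small open disc $B$ around $x$. If $z\in\lambda_\ell\cap B$ and $z\ne x$, then $\omega(z)$ crosses $\omega(x)$ transversally at $y_\ell$. Thus both halves into which $x$ divides $\lambda_\ell\cap B$ lie in the zone of an $\ell$-continuum. The same holds for $x_m$ and $\lambda'_\ell$. After magnification by $1/\|x_m-x\|$, these arcs converge to lines through $0$ and through $v$. Draw $v$ pointing to the right, and let $\theta_\ell\in(0,\pi)$ be the inclination of the two lines with index $\ell$. For large $m$ and $k\ne\ell$, the arcs $\lambda_k$ and $\lambda'_\ell$ cross at a point near $x$, different from $x$ and $x_m$. If $\theta_k<\theta_\ell$, this point lies on their upper halves.

If $C$ has length 4, the crossing point can only have the fifth color. Letting $m\to\infty$, we find that $x$ has five colors. This contradicts Proposition \ref{p_cycles}(b).

Let $C$ have length 5. Number its colors cyclically by $\mathbb Z_5$, and give the diagonal $\{i-1,i+1\}$ the index $i$. Since $E(x)$ has no triangles, we may assume that $B$ contains no continuum of any diagonal. A connected open subset of $B$ missing the colors $i\pm1$ then lies in $F_i$ or in $F_{i+2}\cup F_{i+3}$. Apply this to an open neighborhood of each half-arc with index $i$. Call the half-arc \emph{single} in the first case and \emph{double} otherwise. There are two rules for crossing half-arcs.
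\begin{itemize}
\item If the indices are $i$ and $i+1$, then only the color $i+3$ occurs near the crossing. So both half-arcs are double.
\item If the indices are $i$ and $i+2$, then only the colors $i$ and $i+2$ occur there. If both half-arcs were double, an open set would lie in $F_i\cap F_{i+2}$. So one of them is single.
\end{itemize}
We may assume that $\theta_0$ is the least inclination and, reversing the numbering if necessary, that $\theta_2<\theta_3$. The upper half of $\lambda_0$ crosses $\lambda_1'$, so it is double. It also crosses the upper half of $\lambda_3'$, which is therefore single. But that half crosses $\lambda_2$, so it is double. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l_five}]
Take a node $x$ and a simple cycle $C$ in $z(x)$. Its length is 4 or 5. By Lemma \ref{l_node}, for each edge $e$ of $C$ there is an $e$-continuum $K_e$ through $x$. There is at most one point $y\in\Sp$ with $K_e\subset\omega(y)$. Remove these points, at most five in all, from $\omega(x)$, and let $J$ be a component of what remains. We show that $J$ lies in a single color. Then every component has angle at most $\alpha$, which contradicts $5\alpha<2\pi$.

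For a color $a$ of $C$, let $K_a$ be the union of the two continua $K_e$ with $a\in e$. If $y\in J\cap F_a$, then $K_a$ neither straddles $S(y)$ nor lies on it. Call $a$ \emph{inner} or \emph{outer} at $y$ according to the side on which $K_a$ lies. Consecutive colors of $C$ that are both present at $y$ have the same side. By Proposition \ref{p_zone}(a), near $y$ an inner color does not occur strictly outside $S(x)$, and an outer color does not occur strictly inside.

Suppose that $J$ is not covered by a color outside $C$. Then at each point of some open arc of $J$ there are both an inner and an outer color. Hence, for some $a$ and $c$, the relatively closed set
\[
J_{ac}=\{y\in J: a\text{ is inner and }c\text{ is outer at }y\}
\]
contains an arc. It suffices to show that a maximal such arc $\gamma$ has no endpoint $q$ in $J$.

If $q$ is such an endpoint, then $\mu(q)$ contains neither of the two paths from $a$ to $c$ in $C$. Therefore $\mu(q)\subset\{a,b,c\}$ for some third color $b$. Let $B$ be a small open disc around $q$. In $B$, the set $F_a\cap F_c$ lies on the arc $\omega(x)\cap B$, and by maximality it is not the whole arc. So $B'=B\setminus(F_a\cap F_c)$ is connected.

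Some point of $\gamma\cap B$ lies outside $F_b$, by Proposition \ref{p_cycles}(a). Near this point, the inner side of $\omega(x)$ has only the color $a$, and the outer side has only the color $c$. It follows that each of $F_a\cap F_b$ and $F_c\cap F_b$ disconnects $B'$, and thus contains a continuum in $B$. As $B$ is arbitrarily small, $abc$ is a triangle in $E(q)$. This contradicts Proposition \ref{p_cycles}(a).
\end{proof}

\section{The sphere centered at a multichromatic point}\label{sec_sphere}

In this section and the next we assume that $\R^3$ has a map with nine colors, each the closure of an open set. A cover of a unit sphere by labels is itself a map of that sphere, with the labels as its colors.

\begin{proposition}\label{p_clique}
No continuum has four colors. If $y\in S(u)$, then $\mu(y)$ is not a clique of $E(u)$. No graph $E(u)$ contains $K_4$.
\end{proposition}

\begin{proof}
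If $p$ lies on a continuum with four colors, then the other five colors cover $S(p)$, by Proposition \ref{p_zone}(a). This contradicts Lemma \ref{l_five}. Hence the set $W$ of points with at least four colors contains no continuum.

The set of $y\in S(u)$ for which $\mu(y)$ is a clique is relatively open. If it is nonempty, it has a point outside $W$. By Proposition \ref{p_zone}(b), the multicolor of that point is a triangle $t$, and no point of $S(u)$ has a proper subset of $t$ as its multicolor. So $\{y:\mu(y)=t\}$ is open and closed in the connected set $S(u)\setminus W$. The sphere would then be monochromatic, which is impossible.

Finally, if $E(u)$ contained $K_4$, the other five colors would cover $S(u)$.
\end{proof}

In particular, Section \ref{sec_nodes} applies to our map. A \emph{$k$-bipyramid} is the graph formed by a $k$-cycle and two further vertices, the apexes, each joined to the whole cycle. The aim of this section is the following statement, in which subgraphs need not be induced.

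\begin{lemma}\label{l_bip}
If $E(u)$ contains a $k$-bipyramid, then $k=5$.
\end{lemma}

\begin{proposition}\label{p_merge}
In a map $H_1,\dots,H_5,X$ of $\Sp$, the set $X$ shares a continuum with at least two of the sets $H_i$.
\end{proposition}

\begin{proof}
Suppose that $D=X\cap(H_2\cup\dots\cup H_5)$ contains no continuum. Put $U=\operatorname{Int}H_1$ and $O=\Sp\setminus\bigcup_i H_i$. These sets are open, $O\subset X$, and neither has a pair at distance 1.

Let $y\in O$ and $z\in U$ be at distance 1. A thin open annulus $N$ around $\omega(z)$ misses $H_1$. The connected set $N\setminus D$ contains $y$, and is partitioned by the closed sets $X$ and $H_2\cup\dots\cup H_5$. So it lies in $X$, although its diameter exceeds 1.

Thus $U\cup O$ has no pair at distance 1. By Observation \ref{obs}(c), the sets $\overline{U\cup O},H_2,\dots,H_5$ form a map, contrary to Lemma \ref{l_five}.
\end{proof}

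\begin{proposition}\label{p_three}
Let $t_1,t_2,t_3$ be disjoint triples of colors, and let $K_i\subset S(u)$ be a $t_i$-continuum for $i=1,2,3$. Then $K_1,K_2,K_3$ lie on one circle.
\end{proposition}

\begin{proof}
Suppose they are not coplanar. No two of them share a continuum. So, interchanging $K_1$ and $K_2$ if necessary, we can choose distinct, nonantipodal points $p_1\in K_1\setminus K_3$ and $p_2\in K_2\setminus K_3$ such that no plane contains $K_3\cup\{p_1,p_2\}$. By connectedness, infinitely many planes through $p_1p_2$ meet $K_3$. Choose one that contains neither $u$ nor any of the sets $K_i$, and let $p_3\in K_3$ lie in it.

Let $u'$ be the reflection of $u$ in this plane. The three spheres $S(p_i)$ meet transversally at $u'$, and no $K_i$ lies on $S(u')$. By Proposition \ref{p_zone}(a), near $u'$ the zone $Z(K_i)$ contains one side of $S(p_i)$. Hence the three zones have a common point, and this point has no color.
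\end{proof}

\begin{proof}[Proof of Lemma \ref{l_bip}]
A 3-bipyramid contains $K_4$, so let $k\ge4$. All sets below are restricted to $S(u)$. By Proposition \ref{p_clique}, this sphere is covered by the label $X$ formed by the two apexes, the diagonals of the cycle, and the $7-k$ colors outside the bipyramid.

Fix two consecutive colors of the cycle. Each diagonal contains one of the other $k-2$ colors. For each of these colors, take the union of the diagonal labels containing it. These $k-2$ unions, the outside colors and $X$ form a map with six sets. The unions meet $X$ only in $W$. By Proposition \ref{p_merge}, $X$ shares a continuum with at least two outside colors. Hence $k\le5$.

Now let $k=4$, so that the bipyramid is an octahedron. The sphere is covered by the three labels $X_1,X_2,X_3$ formed by opposite vertices, and by the outside colors $1,2,3$. Call two of these six labels \emph{adjacent} if they share a continuum. The $X_i$ are pairwise nonadjacent, and we have just shown that each is adjacent to at least two of $1,2,3$. By Lemma \ref{l_five}, each $X_i$ contains a nonempty open set meeting no other label. This gives the following property.
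\begin{itemize}
\item[$(*)$] If all continua that $X_i$ shares with other labels lie in a finite union $\Lambda$ of circles, then $X_i$ contains the closure of a component of $S(u)\setminus\Lambda$.
\end{itemize}

\emph{Case 1: the adjacency graph has a perfect matching.} Say $X_i$ is matched with $i$. By Proposition \ref{p_three}, all continua shared by the pairs of a perfect matching lie on one circle. Two matchings with a common pair have the same circle. Let $\Gamma$ be the circle of our matching.

No $X_i$ contains $\Gamma$, since it would then be adjacent to the other two. By $(*)$, for each $i$ there is a color $f(i)\ne i$ that shares with $X_i$ a continuum not contained in $\Gamma$. If $f$ interchanged two indices, we would get a matching that has a common pair with ours but a different circle. So $f$ is a cyclic permutation, and it gives a second matching with a circle $\Gamma'\ne\Gamma$.

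Any further adjacent pair would extend to a matching having a pair in common with each of these two, forcing $\Gamma=\Gamma'$. So there is no further pair, and $(*)$ applies to every $X_i$ with $\Lambda=\Gamma\cup\Gamma'$. But among any three components of the complement of two circles, two coincide or have a common boundary arc. Then two of the $X_i$ are adjacent, a contradiction.

\emph{Case 2: there is no perfect matching.} By Hall's theorem, all $X_i$ are adjacent to the same two colors, say 1 and 2. The labels $3,X_1,X_2,X_3$ are then pairwise nonadjacent.

Suppose that 1 and 2 share a continuum, and take two close points $p,q$ on it. The lune $\{z\in S(u):\|z-p\|<1<\|z-q\|\}$ is open and connected, and it misses both colors. So it lies in one of the four remaining labels, although its diameter exceeds 1.

Thus the adjacency graph is a subgraph of $K_{2,4}$. It has no triangles, so Section \ref{sec_nodes} applies to this six-label map of the sphere. At a node $x$, its graph contains a cycle, necessarily of the form $1,Y,2,Y'$. The circle $S(u)\cap S(x)$ is covered by the other two labels and by the sets $F_1\cap F_2$ and $Y\cap Y'$. The last two sets contain no arcs, so two labels cover the circle. This contradicts Proposition \ref{p_circle}.
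\end{proof}

\section{Nodes in space}

For a 2-cycle $L$ of colors, let $V(L)$ be its set of vertices. The \emph{link} of a vertex $p$ consists of the pairs $ab$ with $pab\in L$. It is a graph in which all degrees are even.

\begin{proposition}\label{p_graph}
Let $L$ be a nonzero 2-cycle of triangles of $E(u)$. Then $|V(L)|\ge7$. If $|V(L)|=7$, then $L$ consists of the ten triangles of a 5-bipyramid. If $|V(L)|\le8$, then every three vertices of $L$ span an edge of $E(u)$.
\end{proposition}

\begin{proof}
Since there is no $K_4$, every link is triangle-free and so has at least four vertices.

Suppose that the link of some $p$ has at least $|V(L)|-2$ vertices. Some triangle of $L$ avoids $p$, and every such triangle contains a vertex not adjacent to $p$. So there is exactly one such vertex $q$, and each triangle of $L$ contains exactly one of $p,q$. As $L$ is a cycle, $p$ and $q$ have the same link. By Lemma \ref{l_bip}, this link is a union of edge-disjoint 5-cycles. If $|V(L)|\le8$, there is only one of them, because a triangle-free graph on six vertices has at most nine edges. In that case $L$ is a 5-bipyramid.

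Such a $p$ would exist if $|V(L)|\le6$, so this is impossible. It also exists if $|V(L)|=7$, since otherwise all links are 4-cycles and $L$ has $28/3$ triangles. Note that every three vertices of a 5-bipyramid span an edge.

Finally, let $|V(L)|=8$, and let $a,b,c$ be pairwise nonadjacent. Each of their links contains at least four of the other five vertices, so some $p$ lies in all three links. The link of $p$ contains $a,b,c$. If it had at most two more vertices, it would be $K_{2,3}$, which has odd degrees. So it has at least six vertices. Then $L$ is a 5-bipyramid, contrary to $|V(L)|=8$.
\end{proof}

By Lemma \ref{l_node}, it follows that \emph{every node has at least seven colors}.

\begin{proposition}\label{p_ring}
Let $0<\|u-v\|<2$ and $V\subset\mu(u)\cap\mu(v)$. Suppose that every three colors of $V$ span an edge of $E(u)$. Then the circle $S(u)\cap S(v)$ is covered by the colors outside $V$.
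\end{proposition}

\begin{proof}
Otherwise an arc of the circle has only colors from $V$. Take a point $y\notin W$ on this arc. It has two or three colors, and we can choose $c\in\mu(y)$ so that $\sigma=\mu(y)\setminus\{c\}$ is a vertex or an edge of $E(u)$. There are $\sigma$-continua shrinking to $u$. For a vertex, this holds because each color is the closure of an open set.

By Proposition \ref{p_zone}(c), the zone of such a continuum contains a spherical disc near $y$, with at most two points removed, that straddles $S(v)$. This connected set lies in $F_c$. Since $v\in F_c$, Condition \ref{cond_map} is violated.
\end{proof}

\begin{proposition}\label{p_isol3}
A node with at most eight colors is isolated.
\end{proposition}

\begin{proof}
Let nodes $u_m\ne u$ tend to such a node $u$. For large $m$ we have $\mu(u_m)\subset\mu(u)$. Apply Propositions \ref{p_graph} and \ref{p_ring} to a cycle at $u_m$. They show that $S(u_m)\cap S(u)$ is covered by two colors.

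On this circle a unit chord subtends an angle $\beta_m>\pi/3$, and $\beta_m\to\pi/3$. By Proposition \ref{p_circle}, one of the two colors contains a forward orbit of the rotation by $6\beta_m-2\pi$. This angle is positive and tends to zero. Passing to the limit along a subsequence, we find a monochromatic great circle of $S(u)$, which is impossible.
\end{proof}

For a square on $S(u)$, the \emph{thin box} over it consists of the points in the same directions from $u$, at distances between $1-\varepsilon$ and $1+\varepsilon$. Its bottom is the face at distance $1-\varepsilon$. For small $\varepsilon$ its opposite sides are more than 1 apart, so Lemma \ref{l_box} applies.

\begin{proposition}\label{p_partner}
If $u$ is a node, then every square on $S(u)$ contains a node.
\end{proposition}

\begin{proof}
Otherwise some thin box over the square has no nodes. By Lemma \ref{l_box}, a continuum with three colors straddles $S(u)$. Since $u$ has at least seven colors, one of these three is a color of $u$. This is impossible.
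\end{proof}

\begin{lemma}\label{l_eight}
No node has fewer than nine colors.
\end{lemma}

\begin{proof}
Let $u$ be such a node. It is isolated, and we put $L=z(u)$. If $|V(L)|=8$, take a node $v\in S(u)$. The circle $S(u)\cap S(v)$ cannot be covered by two colors, so Propositions \ref{p_graph} and \ref{p_ring} give $|V(L)\cap\mu(v)|\le6$. Then $v$ has only seven colors, and we replace $u$ by $v$. Thus we may assume that $L$ is a 5-bipyramid.

For each of its ten triangles $t$, Lemma \ref{l_node} gives a $t$-continuum $K_t$ through $u$. Call a point $y$ \emph{special} if $S(y)$ contains $K_t$ for at least three triangles $t$. A continuum lies on at most two unit spheres, so there are at most $\lfloor 20/3\rfloor=6$ special points. They all lie on $S(u)$. Choose a square on $S(u)$ that avoids them, and let $P$ be a thin box over it.

For $a\in V(L)$ put $K_a=\bigcup_{t\ni a}K_t$. If $y\in P\cap F_a$, then $K_a$ does not straddle $S(y)$. Nor does it lie on $S(y)$, because $a$ belongs to at least four triangles. As before, call $a$ inner or outer at $y$ according to the side of $S(y)$ on which $K_a$ lies. This splits $P\cap F_a$ into two disjoint closed sets. Since $u\in K_a$, the color $a$ can only be inner on the bottom of $P$, and only outer on the top.

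Let $y\in P$ be a node. It has at least five of the seven colors of $L$. Suppose that some of these are inner and some are outer. A 5-bipyramid remains 2-connected after the deletion of at most two vertices. So at least two edges of $L$ join an inner color to an outer one. These edges lie in at least three triangles $t$, and each corresponding $K_t$ lies on $S(y)$. Then $y$ is special, contrary to the choice of $P$.

Hence at every node in $P$ the colors from $V(L)$ are all inner or all outer. Let $D^-$ consist of the bottom and the nodes of the first kind. Let $D^+$ consist of the top and the nodes of the second kind. These sets are closed and disjoint. By Lemma \ref{l_box}, they are joined by a continuum in $P$ with three colors. One of these colors belongs to $V(L)$. It is inner at one point of the continuum and outer at another, which contradicts connectedness.
\end{proof}

\begin{lemma}\label{l_nine}
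Some node has fewer than nine colors.
\end{lemma}

\begin{proof}
Nodes exist. Suppose that all of them have nine colors. Let the unit spheres around three nodes $u_1,u_2,u_3$ meet transversally at $y$. The functions $\|x-u_i\|-1$ are local coordinates near $y$. In a small coordinate cube centered at $y$, no monochromatic continuum joins opposite faces. Every such cube therefore contains a node, and so $y$ is a node.

Take a node $u$ and a node $v\in S(u)$. Apply Proposition \ref{p_partner} to a square centered at angular distance $50^\circ$ from $v$. It gives a node $w\in S(u)$ with $0<\angle vuw<120^\circ$. The triangle $uvw$ has circumradius less than 1, so the three unit spheres around its vertices meet transversally. Hence the circle $S(u)\cap S(v)$ contains a node $y$.

Let $R$ be the rotation of this circle by $\alpha$. The points $u,v,y,Ry$ form a regular tetrahedron, so $Ry$ is also a node. Repeating this step, we find that nodes are dense in the circle. Then the whole circle lies in $W$, contrary to Proposition \ref{p_clique}.
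\end{proof}

\section{Proof of the Main Result}

\textbf{Proof of Theorem \ref{t_main}.}
Suppose that $\R^3$ has a proper 9-coloring. By \cite[Theorem 1.1]{KKV} it has a measurable one. Proposition \ref{p_map} then gives a map with nine colors, each the closure of an open set. For this map Lemmas \ref{l_eight} and \ref{l_nine} contradict each other. The upper bound is that of \cite{Coulson,RT}. \qed

\medskip
\textbf{Proof of Theorem \ref{t_sphere}.}
By Proposition \ref{p_map}, a proper measurable 5-coloring of $\Sp$ would give a map with five colors. This contradicts Lemma \ref{l_five}. \qed

\section{Conclusion}

By the de Bruijn--Erd\H{o}s theorem, some finite unit-distance graph in $\R^3$ has chromatic number at least 10. Our proof gives no bound on its size.

In Lemmas \ref{l_five} and \ref{l_eight}, boundaries of unit curvature are controlled by a count. The sphere around a vertex needs many exceptional points. Each of them is the center of a unit sphere containing a boundary at that vertex, and a boundary has very few such centers. For six colors on a surface this count breaks down, because a unit arc may end at an ordinary trichromatic point. For this reason the method does not decide whether $\chi(\R^2)$ is 6 or 7, and it leaves open Question 2 of \cite{SV}. The same difficulty arises at the next step in space.

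\begin{question}
Is there a map of the sphere of radius 1 with six colors, in the sense of Condition \ref{cond_map}?
\end{question}

The general position count from the Introduction makes sense in every dimension.

\begin{question}
Does $\chi(\R^d)\ge\binom{d+2}{2}$ hold for all $d\ge2$? In particular, is $\chi(\R^4)\ge15$?
\end{question}

\section{Appendix. Two auxiliary proofs}

\textbf{Proof of Proposition \ref{p_map}.}
Let $A_a$ be the set of points of color $a$ at which this color has density 1. These sets cover almost all of $M$. Say that $z$ \emph{sees} $a$ if $\omega(z)$ meets $A_a$. No point of $A_a$ sees $a$. We begin with the following claim.

\emph{Let $x\in A_a$ and $z\in\omega(x)$, and let $w$ be a unit tangent vector to $M$ at $z$, transversal to $\omega(x)$. Let $\delta>0$, and let $r$ be sufficiently small. Consider a curve of length $r$ within distance $2r$ of $z$, whose unit tangent stays sufficiently close to $w$. Then, outside a set of length $\delta r$, every point $z'$ of the curve has $\omega(z')\cap A_a$ of positive $(n-1)$-dimensional measure.}

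Indeed, as $z'$ moves along the curve, $\omega(z')$ moves near $x$ in one direction, with normal speed bounded below. An exceptional set of length $\delta r$ would sweep out a set of measure at least $c\delta r^n$ within distance $4r$ of $x$, meeting $A_a$ in a null set. Here $c>0$ does not depend on $r$. For small $r$ this is impossible, since $x$ is a density point.

Put $G_a=\operatorname{Int}\overline{A_a}$, and let $N_a$ be the open set of points at distance 1 from some point of $G_a$. The open set $U_a=G_a\setminus\overline{N_a}$ has no pair at distance 1. By Observation \ref{obs}(c), it suffices to show that $\bigcup_aU_a$ is dense.

Suppose that a nonempty open set $V$ misses all $U_a$. Shrinking $V$, we may assume that for each $a$ either $V\cap A_a=\emptyset$ or $V\subset G_a$. Let $1,\dots,m$ be the colors of the second kind. For them $V\subset\overline{N_a}$, and after a further shrinking $V\subset N_a$.

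We show by induction on $i\le m$ that some point of $V$ sees $1,\dots,i$. The case $i=0$ is trivial. Let $i<m$, let $z\in V$, and let $x_a\in A_a\cap\omega(z)$ for $a\le i$. The set $G_{i+1}\cap\omega(z)$ is nonempty and relatively open. So it contains a point $x$ such that $\omega(x)$ is transversal at $z$ to every $\omega(x_a)$. Choose $w$ tangent to $\omega(x)$ and transversal to every $\omega(x_a)$. Apply the claim to these $i$ colors with $\delta<1/m$ and a common small $r$. Since $A_{i+1}$ is dense in $G_{i+1}$, there is $x'\in A_{i+1}$ so close to $x$ that $\omega(x')\cap V$ contains a curve as in the claim. Some point of this curve sees $1,\dots,i$, and every point of it sees $i+1$.

Finally, take $z\in V$ that sees $1,\dots,m$. Apply the claim to parallel coordinate segments filling a small neighborhood of $z$. It follows that a subset of $V$ of positive measure sees all these colors. Some point of this subset lies in $A_a$ with $a\le m$, a contradiction. \qed

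\medskip
\textbf{Proof of Lemma \ref{l_box}.}
Suppose that there is no such continuum. For each $n$-element set $t$, split $F_t\cap P$ into two disjoint closed parts, a negative one containing $F_t\cap D^-$ and a positive one containing $F_t\cap D^+$. In the same way, the hypothesis gives locally constant functions
\[
g_a:F_a\cap P\to\{-1,1\}^{n-1}
\]
whose $i$-th coordinate equals $\pm1$ on the side $x_i=\pm1$.

Simplicial approximation of slightly smaller boxes gives $n$-chains $P_j$ of $\mathcal T_j$ supported in $P$. We choose them so that every compact subset of the interior of $P$ is eventually covered with coefficient 1, and $\partial P_j$ is a sum of $2n$ chains converging to the faces. Send each vertex $v$ with assigned color $a$ to $g_a(v)$, and extend linearly to a map $g$ into $[-1,1]^{n-1}$. Fix an interior point $p$ of this cube that lies in no convex hull of $n-1$ of its corners. From now on $j$ is large.

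Call an $(n-1)$-simplex \emph{marked} if its image contains $p$. Every $n$-simplex has an even number of marked faces. Adjacent vertices of one color have the same image, so a marked simplex has a type $t$. It lies close to exactly one of the two parts of $F_t\cap P$, and we give it the sign of that part.

No simplex near a side is marked. Marked simplices near the bottom are negative, and those near the top are positive. On the top chain, $g$ has degree 1 modulo 2: the linear homotopy to the coordinate projection keeps the boundary of that chain away from $p$. So $\partial P_j$ has an odd number of positive marked simplices. Equivalently,
\begin{equation}\label{eq_odd}
\sum_{s\in P_j}\#\{\text{positive marked faces of }s\}\equiv1\pmod2 .
\end{equation}

If all marked faces of $s$ have one sign, then $s$ contributes 0 to \eqref{eq_odd}. This is the case when $s$ has no type, since its marked faces then have the same type. The remaining simplices lie close to $W\cap P$. Consider those in a small neighborhood of a point $x\in W\cap P$. For a face of type $t$ in this neighborhood, both its sign and whether it is marked depend only on $t$.

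If $x\in D^-\cup D^+$, all the signs agree. If $x$ lies on a side, no face is marked. In both cases each simplex contributes 0. Otherwise $x$ is an interior point of $P$ and is not a node. Then the simplices near a small piece $Q$ contribute, modulo 2, the number of positive marked types in $z(Q)$. This is 0, because $Q$ contains no nodes.

By compactness, $W\cap P$ is covered by finitely many disjoint pieces, each lying in one of these neighborhoods. So the sum in \eqref{eq_odd} is even, a contradiction. \qed

\end{document}
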